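\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bN}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M_F(\R^d)}
\newcommand{\Ran}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\supp}{\operatorname{supp}}

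\title{Range convergence and sharp one-arm asymptotics\\for near-critical percolation clusters in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Bernoulli bond percolation on $\Z^d$, $d\ge11$, we find the scaling limit of the finite cluster of the origin, as a measure and as a compact set, throughout the window $p=p_c+\lambda n^{-2}$. We also show that slightly above $p_c$ the probability that the cluster is finite and reaches distance $r$ decays exponentially on the scale $(p-p_c)^{-1/2}$, with prefactor $r^{-2}$. Together these results give the exact scaling function of the one-arm probability, the asymptotics $\theta(p)\sim A(p-p_c)$, and first-order asymptotics for all moments of the finite supercritical cluster. In particular, the supercritical exponents for the correlation length and the susceptibility are $1/2$ and $1$.
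\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cC$ be the cluster of the origin in Bernoulli bond percolation on $\Z^d$, with law $\bP_p$ and critical point $p_c$. Put
\[
\eps:=|p-p_c|,\qquad \theta(p):=\bP_p(|\cC|=\infty),\qquad
\mu_n:=\frac1{\fa n^4}\sum_{x\in\cC}\delta_{x/n},
\]
and write $|\mu|$ for the total mass of a measure $\mu$. Cabezas, Croydon, Fribergh and Kawamoto \cite[Theorems 1.1 and 1.3]{CCFK} proved that for $d\ge11$ there are constants $\fa,\gamma>0$ such that, for each $a>0$,
\begin{equation}\label{eq:crit}
n^2\,\bP_{p_c}\bigl((\mu_n,n^{-1}\cC)\in\cdot\,;\ |\mu_n|>a\bigr)\ \Longrightarrow\
\bN\bigl((\mu,\Ran)\in\cdot\,;\ |\mu|>a\bigr).
\end{equation}
Here $\bN$ is the canonical measure of $(\frac12\Delta,\gamma)$-super-Brownian motion, $\mu$ is its total occupation measure and $\Ran=\supp\mu$. They deduced that $r^2\bP_{p_c}(0\lr\partial B_r)$ tends to $\theta_1:=\bN(\Ran\not\subset\overline B_1)$.

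These results concern the single value $p=p_c$. Scaling theory predicts that $r^2\bP_p(0\lr\partial B_r)$ is asymptotically a function of $r^2(p-p_c)$. It also predicts that finite clusters at $p_c+\eps$ resemble clusters at $p_c-\eps$. We prove both predictions. The second requires estimates on large finite clusters in the slightly supercritical phase, and obtaining these was an open problem.

\subsection{Main results}

In Theorems \ref{thm:A}--\ref{thm:E} the model is nearest-neighbour percolation with $d\ge11$, and $\eps\le\eps_0$ for a small constant $\eps_0=\eps_0(d)>0$. For $b\in\R$ we set
\[
\bN^b:=e^{-b^2|\mu|/(2\gamma)}\,\bN,\qquad \Phi(b):=\bN^b(\Ran\not\subset\overline B_1),\qquad b_+:=b\vee0 .
\]
The function $\Phi$ is even, continuous and positive, and $\Phi(0)=\theta_1$. One new lattice constant $\kappa\in(0,\infty)$ appears. It is defined in \eqref{eq:alpha}.

\begin{theorem}[Measure and range convergence]\label{thm:A}
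Let $n\to\infty$ with $n^2(p-p_c)\to\lambda\in\R$, and put $b=\kappa\lambda$. Then $n^2\theta(p)\to2b_+/\gamma$ and, for every $a>0$,
\[
n^2\,\bP_p\bigl((\mu_n,n^{-1}\cC)\in\cdot\,;\ a<|\mu_n|<\infty\bigr)\ \Longrightarrow\
\bN^b\bigl((\mu,\Ran)\in\cdot\,;\ |\mu|>a\bigr).
\]
\end{theorem}

Write $Q_{z,r}$ for the lattice $\ell_\infty$ box of radius $r$ around $z$, and $Q_r=Q_{0,r}$.

\begin{theorem}[Lower mass bound]\label{thm:B}
For each $L>0$ there are $c,C>0$ such that, for all integers $r\ge1$ and all $p\le p_c+Lr^{-2}$, $z\notin Q_{3r}$ and $\eta>0$,
\[
\bP_p\bigl(0\lr Q_{z,r},\ |\cC\cap Q_{z,2r}|\le\eta r^4\bigr)\le C\exp(-c\eta^{-1/3})\,\bP_p(0\lr Q_{z,2r}).
\]
\end{theorem}

At $p_c$, and in view of \cite[Lemma 2.2]{CCFK}, this replaces the bound $\eta^{1/4}$ of \cite[Theorem 2.1]{CCFK} by a stretched exponential. The next result holds at all scales, inside and outside the window.

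\begin{theorem}[Finite clusters]\label{thm:C}
There are $c,C,\zeta>0$ such that, on both sides of $p_c$ and for all $r,m\ge1$,
\begin{gather}
c\,r^{-2}e^{-Cr\sqrt\eps}\ \le\ \bP_p\bigl(0\lr\partial B_r,\ |\cC|<\infty\bigr)\ \le\ C\,r^{-2}e^{-cr\sqrt\eps},\label{eq:radius}\\
\bP_p(m\le|\cC|<\infty)\ \le\ C\,m^{-1/2}\exp\bigl(-c\min\{\eps^2m,\,m^\zeta\}\bigr).\label{eq:volume}
\end{gather}
\end{theorem}

Combining these theorems gives exact asymptotics.

\begin{theorem}[Sharp one-arm asymptotics]\label{thm:D}
Let $r\to\infty$ and $p\to p_c$, and put $b=\kappa r^2(p-p_c)$. If $b$ stays bounded, then
\[
\bP_p\bigl(0\lr\partial B_r,\ |\cC|<\infty\bigr)\sim r^{-2}\,\Phi(b).
\]
If $b$ stays bounded below (it may tend to $+\infty$), then
\[
\bP_p(0\lr\partial B_r)\sim r^{-2}\bigl(\Phi(b)+2b_+/\gamma\bigr).
\]
\end{theorem}

\begin{theorem}[Amplitudes]\label{thm:E}
As $p\downarrow p_c$ we have $\theta(p)\sim2\kappa\eps/\gamma$. For each integer $k\ge1$, as $p\to p_c$ from either side,
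\[
\E_p\bigl[|\cC|^k;\ |\cC|<\infty\bigr]\sim(2k-3)!!\;\fa^k\gamma^{k-1}(\kappa\eps)^{1-2k},\qquad(-1)!!:=1 .
\]
\end{theorem}

Thus the supercritical correlation length, susceptibility and gap exponents are $1/2$, $1$ and $2$. The ratio of the two susceptibility amplitudes is $1$.

\subsection{Discussion on the dimension}

Let $\tau(x,y):=\bP_{p_c}(x\lr y)$. The proofs of Theorems \ref{thm:B} and \ref{thm:C} use only $d>6$ and
\begin{equation}\label{eq:2pt}
\tau(x,y)\asymp(1\vee|x-y|)^{2-d},
\end{equation}
which holds for $d\ge11$ \cite{Har08,FH17}. The other three theorems also use \eqref{eq:crit}. All five therefore hold in any dimension $d>6$ in which \eqref{eq:2pt} and \eqref{eq:crit} are verified. We do not treat spread-out models.

\subsection{Related work}

\emph{At and below $p_c$.} The limit \eqref{eq:crit} rests on the $k$-point asymptotics of Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS26}. Independently, Blanc-Renaudie and Hutchcroft \cite{BRH} proved a critical limit theorem in stronger topologies, for very large $d$ and for spread-out models. For $p\le p_c$, the estimate \eqref{eq:radius} is due to Kozma and Nachmias \cite{KN11}, Chatterjee, Hanson and Sosoe \cite{CHS}, and Hutchcroft, Michta and Slade \cite{HMS}. Sharp subcritical estimates are developed in \cite{BN,LS}, and we claim no novelty for the subcritical half of Theorem \ref{thm:E}. The exponent $1/3$ of Theorem \ref{thm:B} appears in \cite[Theorem 4]{CHS} for the mass around the origin, where it is shown to be optimal.

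\emph{Above $p_c$.} The order $\theta(p)\asymp\eps$ is classical \cite{BA91}. For fixed $p>p_c$, finite connections decay exponentially as a consequence of \cite{GM}, and Ornstein--Zernike asymptotics were obtained in \cite{AK}. The general bound on the supercritical correlation length is $\exp(C\eps^{-2})$ \cite{DKT}. Gu, Hutchcroft and Li \cite{GHL} recently found the orders of the diffusivity, the time constant and the slab thresholds in high dimensions. They point out that a sharp theory of large finite clusters remains open there. On nonamenable graphs such a theory is due to Hutchcroft \cite{Hut1}.

\emph{Methods.} Proposition \ref{prop:cap} combines Hutchcroft's sprinkled repulsion argument \cite[Section 2]{Hut2} with the differential inequality of Duminil-Copin and Tassion \cite{DCT}. Capacity bounds disconnection probabilities for $p$ near $1$ in \cite{DGRSY}, and it is used at $p_c$ in \cite{ASS}. Our regular vertices adapt those of \cite{KN11}, and we count them as one does for greedy lattice animals \cite{CGGK}. Iteration over annuli is taken from \cite{CCFK}. Likelihood ratios along an exploration go back to \cite{AKN}; see also \cite{DM}. That the results of \cite{CCHS25} should give mixing between distant parts of a cluster is remarked in \cite{BRH}.

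\subsection{The canonical measure of super-Brownian motion}

We use three facts. The first two are recorded in \cite{CCFK}: the law of $|\mu|$ under $\bN$ has no atoms, and
\begin{equation}\label{eq:sbm}
\bN[1-e^{-s|\mu|}]=\sqrt{2s/\gamma},\qquad \bN(\Ran\not\subset\overline B_r)=\theta_1r^{-2}\in(0,\infty).
\end{equation}
For the third, call a function on $\R^d$ \emph{periodic} if it is continuous and invariant under $\ell\Z^d$ for some $\ell>0$. For periodic $\phi>0$, the function $w_\phi(y):=\bN[1-e^{-\mu(\phi(y+\cdot))}]$ is positive and periodic. It solves
\begin{equation}\label{eq:pde}
\tfrac12\Delta w=\tfrac\gamma2w^2-\phi
\end{equation}
in the sense of distributions \cite{Isc,LG}. It is the only positive solution with that period. Indeed, the difference $D$ of two such solutions $w,w'$ satisfies $\Delta D=\gamma(w+w')D$, and integrating against $D$ over a period cell gives $D=0$.

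\subsection{The key formulas}

Two formulas drive the proofs. The first says that a finite supercritical cluster has small Newtonian capacity:
\begin{equation}\label{eq:key}
\E_p\bigl[e^{c\eps^2\Cp(\cC)}-1;\ |\cC|<\infty\bigr]\le\theta(p),\qquad p>p_c .
\end{equation}
Up to the scale $\eps^{-1/2}$ we show that capacity is comparable to volume, and this leads to Theorem \ref{thm:C}.

The second concerns the magnetization $M(x)$ in a varying field $h$. Informally, it reads
\[
\partial_pM(x)\approx\alpha\sum_uM(u)\,\partial_{h(u)}M(x),
\]
and it is an asymptotically exact form of an inequality of Aizenman and Barsky \cite{AB87}. We prove it for $p<p_c$, solve it along characteristics starting from \eqref{eq:crit}, and reach $p>p_c$ by analytic continuation in $\lambda$.

\subsection{Notation and known inputs}

We write $\{0\lr\partial B_r\}=\{\cC\not\subset\overline B_r\}$, where $\overline B_r$ is the closed Euclidean ball. The set $\partial Q_{z,r}$ consists of the vertices at $\ell_\infty$ distance exactly $r$ from $z$. Diameters are taken in $\ell_\infty$. An edge is \emph{inside} a vertex set $A$ if both its ends lie in $A$. A connection \emph{in} $A$ uses only such edges, and \emph{off} $A$ means in $\Z^d\setminus A$. The cluster of $x$ is $\cC_x$, and $\chi(p)=\E_p|\cC|$. Finite measures carry the weak topology and compact sets the Hausdorff metric. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$ unless indicated.

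The following results hold when $d>6$ and \eqref{eq:2pt} is satisfied.
\begin{enumerate}[label=(K\arabic*),leftmargin=3em]
\item\label{K1} $\bP_{p_c}(|\cC|\ge m)\lesssim m^{-1/2}$ \cite{BA91}. For $p<p_c$ we have $\chi(p)\asymp\eps^{-1}$ and $\E_p|\cC|^k\le(2k-3)!!\,\chi(p)^{2k-1}$ \cite{AN84}. Consequently $\bP_p(|\cC|\ge m)\lesssim m^{-1/2}e^{-c\eps^2m}$ for $p\le p_c$.
\item\label{K2} Uniformly over subgraphs of $\Z^d$, the critical cluster of a vertex $x$ in the subgraph has a vertex at intrinsic distance $\ell$ from $x$ with probability $\lesssim1/\ell$ \cite{KN09}.
\item\label{K3} For $r>0$ and $\ell\ge1$, the $\bP_{p_c}$-probability that an open path of at most $\ell$ edges joins $0$ to a vertex at $\ell_\infty$ distance at least $r$ is $\lesssim r^{-2}e^{-cr^2/\ell}$ (\cite{KN11} and \cite[Theorem 2]{CHS}).
\item\label{K4} The bounds \eqref{eq:radius} hold for $p\le p_c$ (\cite[Theorem 1]{CHS} and \cite{HMS}).
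\item\label{K5} There is a probability measure $\nu$, the incipient infinite cluster measure, with the following property. For every function $g$ of finitely many edges,
$\E_{p_c}[g\mid0\lr V\text{ off }D]\to\nu(g)$ as $r\to\infty$, uniformly over $V,D\subset\Z^d\setminus Q_r$ for which the conditioning has positive probability \cite[Theorem 1.1]{CCHS25}.
\end{enumerate}
The last result is stated in \cite{CCHS25} for arbitrary sequences $(V_r,D_r)$, which is equivalent to uniformity.

\section{Extrinsic lower mass bound}\label{sec:lmb}

A cluster with few vertices has a small intrinsic sphere at every dyadic scale, and it is unlikely to travel far from a small sphere. We turn this into an inequality that is linear in the expected volume. It can then be summed over clusters, which makes it valid under any boundary condition. We first record two ways of moving away from $p_c$.

\subsection{Changing the parameter}

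Let $p>p_c$. In the monotone coupling, a $p$-open path of length $\ell$ is $p_c$-open with conditional probability $(p_c/p)^\ell$, and a geodesic then remains a geodesic. So \ref{K2} and \ref{K3} hold at $p$ with an extra factor $(p/p_c)^\ell$. They hold unchanged for $p<p_c$; for \ref{K2}, view $p$-percolation as critical percolation on a random subgraph. Taking $\ell=r^2$ in both gives
\begin{equation}\label{eq:arm}
\bP_p(0\lr\partial Q_r)\lesssim_Lr^{-2}\qquad\text{for }p\le p_c+Lr^{-2}.
\end{equation}

Next fix $m\ge1$. Query the edges touching the known part of $\cC$ one at a time. Stop when $\cC$ is fully known or more than $m$ vertices have been found. Suppose that $i$ open and $j$ closed edges were seen. For $|q-p_c|\le\eps_0$ and \emph{complex} $p$, put
\[
W:=(p/q)^i\bigl((1-p)/(1-q)\bigr)^j .
\]
If $p\in(0,1)$ and the event $E$ is determined by this exploration, then $\bP_p(E)=\E_q[W;E]$.

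\begin{lemma}\label{lem:RN}
We have $D:=\E_q|W-1|^2\lesssim|p-q|^2\,\E_q[|\cC|\wedge m]\,e^{C|p-q|^2m}$. Moreover, for every event $E$,
\[
\E_q[|W|;E]\le\bP_q(E)+\sqrt{D\,\bP_q(E)} .
\]
\end{lemma}

\begin{proof}
The number $T$ of queries is at most $2d(|\cC|\wedge m)$. Let $W_k$ be the ratio after $k\wedge T$ queries, and put $\sigma^2=|p-q|^2/(q(1-q))$. Then $W_k$ is a martingale whose increments have conditional second moment $\sigma^2|W_k|^2\one\{T>k\}$. Hence $D_k:=\E_q|W_k-1|^2$ satisfies
\[
D_{k+1}\le(1+2\sigma^2)D_k+2\sigma^2\,\bP_q(T>k).
\]
This gives $D\le2\sigma^2e^{4d\sigma^2m}\E_qT$. The second claim is Cauchy--Schwarz.
\end{proof}

Taking $q=p_c$ and using \ref{K1} gives $\bP_p(|\cC|>m)\lesssim m^{-1/2}$ for $m\le\eps^{-2}$. It follows that, for all $m\ge1$,
\begin{equation}\label{eq:apriori}
\bP_p(|\cC|\ge m)\lesssim m^{-1/2}+\eps,\qquad\theta(p)\lesssim\eps,\qquad\E_p[|\cC|\wedge m]\lesssim\sqrt m+\eps m .
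\end{equation}

\subsection{Crossings with few vertices}

\begin{lemma}\label{lem:thin}
Let $r\ge1$ and $p\le p_c+Lr^{-2}$. Let $\mathcal K$ be the cluster of a vertex $x$ in any subgraph of $\Z^d$. For every $v>0$,
\[
\bP_p\bigl(\mathcal K\not\subset Q_{x,r},\ |\mathcal K|\le v\bigr)\lesssim_Lr^{-4}\,\E_p[|\mathcal K|\wedge v].
\]
\end{lemma}

\begin{proof}
Put $m=\E_p[|\mathcal K|\wedge v]$. Let $S_t$ and $\mathcal K_t$ be the intrinsic sphere and ball of radius $t$ around $x$. Since $\sum_t|S_t|\one\{|\mathcal K_t|\le v\}\le|\mathcal K|\wedge v$, for each $i\ge0$ there is a deterministic integer $t_i\in[2^i-1,2^{i+1}-2]$ with
\[
\E_p\bigl[|S_{t_i}|;\ |\mathcal K_{t_i}|\le v\bigr]\le2^{-i}m .
\]
Note that $t_0=0$. Choose $I$ with $2^I\le r^2<2^{I+1}$, and put $\rho_i=(1-2^{-1/4})2^{-(I-i)/4}r$. Then $\sum_{i\le I}\rho_i\le r$.

Consider a geodesic from $x$ to a vertex outside $Q_{x,r}$. After time $t$ it runs off $\mathcal K_{t-1}$, and the edges there are independent of $S_0,\dots,S_t$. There are two cases.

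If the geodesic has length at least $t_I+2^I$, then the cluster off $\mathcal K_{t_I-1}$ of some vertex of $S_{t_I}$ has intrinsic radius at least $2^I$. Otherwise, cut the geodesic at the times $t_0<\dots<t_I$. For some $i$, the piece starting in $S_{t_i}$ has $\ell_\infty$ displacement at least $\rho_i$, and this piece has at most $2^{i+2}$ edges.

Apply \ref{K2} in the first case and \ref{K3} in the second, with a union bound over the starting vertex. The probability in the lemma is then at most a constant times
\[
m\,2^{-2I}+\sum_{i\le I}m\,2^{-i}\rho_i^{-2}e^{-c\rho_i^2/2^i}
\lesssim mr^{-4}\Bigl(1+\sum_{j\ge0}2^{3j/2}e^{-c2^{j/2}}\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:annulus}
Let $r\ge1$ and $p\le p_c+Lr^{-2}$. Let $A\subset H\subset\Z^d$ with $A$ finite and $0\in H$, and let $\cC^H$ be the cluster of $0$ in $H$. Condition on all edges that are not inside $A$. Then the probability that $|\cC^H\cap A|\le v$ and that $\cC^H$ contains an open path in $A$ of diameter greater than $2r$ is $\lesssim_Lv/r^4$.
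\end{lemma}

\begin{proof}
The set $\cC^H\cap A$ is a union of clusters of $A$, which we reveal in turn. At step $i$, pick a vertex $x_i\in A$ that is known to lie in $\cC^H$ and is not in $\mathcal K_1\cup\dots\cup\mathcal K_{i-1}$. Reveal its cluster $\mathcal K_i$ in $A$. Given the past, this is a percolation cluster in $A\setminus(\mathcal K_1\cup\dots\cup\mathcal K_{i-1})$. Stop when no such vertex exists or more than $v$ vertices have been revealed.

On the event in question, some step has $\mathcal K_i\not\subset Q_{x_i,r}$ and $|\mathcal K_i|\le v$. By Lemma \ref{lem:thin}, this has probability $\lesssim_Lr^{-4}\E\sum_i(|\mathcal K_i|\wedge v)$. The sum is at most $2v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $s\le r/4$ be a positive integer and $k=\lfloor r/4s\rfloor$. For $0\le j\le k$ put $H_j=\Z^d\setminus Q_{z,2r-4js}$, and for $j\ge1$ put $A_j=H_j\setminus H_{j-1}$. Let $T_j$ be the event of Lemma \ref{lem:annulus} for $A_j\subset H_j$, with $s$ in place of $r$ and $v=\delta s^4$. Fix $\delta=\delta(L)$ so that its conditional probability is at most $1/16$.

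Neither $T_1,\dots,T_{j-1}$ nor $\{0\lr Q_{z,2r}\}$ depends on the edges inside $A_j$. So, given $0\lr Q_{z,2r}$, at least half of the $T_j$ occur with probability at most $2^k16^{-k/2}=2^{-k}$. If $\eta r^4\le\delta s^4k/2$, the event in the theorem forces at least half of them to occur.

We may assume that $\eta$ is small. We may also assume $\eta\ge r^{-3}$, since otherwise the event is empty. Then $s=\lceil(16\eta/\delta)^{1/3}r\rceil$ meets the requirements, and $k\asymp_L\eta^{-1/3}$.\qed

\section{Finite supercritical clusters}\label{sec:finite}

This section proves Theorem \ref{thm:C}. By \ref{K1} and \ref{K4} we may assume $p>p_c$. We first prove \eqref{eq:key}. We then show that half the vertices of any large connected set have a sparse neighbourhood, so that capacity is bounded below by volume. Finally, Lemma \ref{lem:annulus} shows that a long cluster gains capacity of order $\eps^{-2}$ in a positive fraction of the annuli of width $\eps^{-1/2}$ that it crosses.

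Let $G(x,y)\asymp(1\vee|x-y|)^{2-d}$ be the Green function of simple random walk. For finite $S$, the reciprocal of $\Cp(S)$ is the least energy $\sum_{x,y}\sigma(x)\sigma(y)G(x,y)$ of a probability measure $\sigma$ on $S$. Capacity is increasing, and $\Cp(S)\gtrsim|S|^{1-2/d}$. The equilibrium measure $e_S$ on $S$ has mass $\Cp(S)$ and satisfies $\sum_ye_S(y)G(y,u)=1$ for $u\in S$.

\subsection{The capacity of a finite cluster}

Write $\partial_eS$ for the set of pairs $(u,v)$ of neighbours with $u\in S$ and $v\notin S$. As in \cite{Hut2}, put
\[
\Psi_q(S):=\sum_{(u,v)\in\partial_eS}\bP_q(v\lr\infty\text{ off }S).
\]

\begin{lemma}\label{lem:Psi}
For all finite $S$ and $q\in(p_c,1)$, we have $\Psi_q(S)\gtrsim(q-p_c)\Cp(S)$.
\end{lemma}

\begin{proof}
Fix a box $\Lambda\supset S$ and let $f(t)=\sum_{(u,v)\in\partial_eS}\bP_t(v\lr\Lambda^c\text{ off }S)$. Let $U$ consist of $S$ together with all vertices of $\Lambda\setminus S$ that are not joined to $\Lambda^c$ off $S$. Then
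\[
f(t)=\E_t|\partial_eS\cap\partial_eU| .
\]
Write $\tau^A(x,y)=\bP_{p_c}(x\lr y\text{ in }A)$, with value $0$ unless $x,y\in A$. The event that $U$ equals a given set is independent of the edges inside that set. Russo's formula therefore gives, for $t\ge p_c$,
\[
f'(t)\ge\E_t\,\Sigma(U),\qquad\text{where}\quad
\Sigma(U):=\sum_{(u,v)\in\partial_eS}\ \sum_{(a,a')\in\partial_eU}\tau^{U\setminus S}(v,a).
\]

Now fix a finite set $U\supset S$ and $y\in S$. By \cite{DCT}, we have $p_c\sum_{(a,a')\in\partial_eU}\tau^U(y,a)\ge1$. For $a\in S$ we bound $\tau^U(y,a)$ by $\tau(y,a)$. For $a\notin S$ we cut a path from $y$ to $a$ at its last visit to $S$ and use the BK inequality. This yields
\[
1\le\sum_{(a,a')\in\partial_eS\cap\partial_eU}\tau(y,a)
+\sum_{(u,v)\in\partial_eS}\tau(y,u)\sum_{(a,a')\in\partial_eU}\tau^{U\setminus S}(v,a).
\]
Multiply by $e_S(y)$ and sum over $y$. Since $\tau\lesssim G$, we obtain
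\[
\Cp(S)\lesssim|\partial_eS\cap\partial_eU|+\Sigma(U).
\]
Thus $f+f'\gtrsim\Cp(S)$ on $[p_c,q]$. Integrating $(e^tf)'$ gives $f(q)\gtrsim(q-p_c)\Cp(S)$. Finally let $\Lambda\uparrow\Z^d$.
\end{proof}

\begin{proposition}\label{prop:cap}
Inequality \eqref{eq:key} holds. Consequently, for each $\delta>0$ and all $u\ge\delta\eps^{-2}$,
\begin{equation}\label{eq:captail}
\bP_p\bigl(|\cC|<\infty,\ \Cp(\cC)\ge u\bigr)\lesssim_\delta\eps\,e^{-c\eps^2u}.
\end{equation}
\end{proposition}

\begin{proof}
Put $q=(p+p_c)/2$ and couple $\omega_q\le\omega_p$ monotonically. Given $\omega_q$, each $q$-closed edge is $p$-open independently with probability $s=(p-q)/(1-q)\ge\eps/2$. Let $I$ be the union of the infinite $q$-clusters. When $0\notin I$, let $\cC'$ be the $p$-cluster of $0$ off $I$, and let $N$ be the number of edges between $\cC'$ and $I$.

The $p$-cluster $\cC$ is finite exactly when $0\notin I$, the set $\cC'$ is finite, and these $N$ edges are $p$-closed. In that case $\cC=\cC'$. Given $\omega_q$ and $\cC'$, the $N$ edges are all $p$-closed with probability $(1-s)^N$. Therefore
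\[
\E[e^{sN};\ |\cC|<\infty]\le\E[(1-s)^{-N};\ |\cC|<\infty]\le1 .
\]

Given $\cC=S$ with $S$ finite, $\omega_q$ off $S$ is still $q$-percolation. Hence $\E[N\mid\cC=S]=\Psi_q(S)$. Jensen's inequality and Lemma \ref{lem:Psi} give $\E_p[e^{c\eps^2\Cp(\cC)};|\cC|<\infty]\le1$. Subtracting $\bP_p(|\cC|<\infty)$ yields \eqref{eq:key}. Markov's inequality and \eqref{eq:apriori} yield \eqref{eq:captail}.
\end{proof}

\subsection{Regularity}

For the rest of the section, $R:=\lfloor c_0\eps^{-1/2}\rfloor$, where the small constant $c_0$ is chosen in the next proof. By decreasing $\eps_0$ we may take $R$ as large as we wish.

\begin{lemma}\label{lem:expmom}
Let $1\le s\le2R$ and $y\in Q_s$. The number $X$ of vertices of $Q_s$ joined to $y$ in $Q_{2R}$ satisfies $\E_p[e^{cX/s^4}-1]\lesssim s^{-2}$.
\end{lemma}

\begin{proof}
For $x,x'\in Q_{2R}$, \eqref{eq:2pt} gives
\[
\sum_u\tau(x,u)\tau(u,x')\lesssim(1\vee|x-x'|)^{4-d}\lesssim R^2\tau(x,x').
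\]
Obtain $\omega_p$ from $\omega_{p_c}$ by independent sprinkling, and cut a $p$-open self-avoiding path at the edges that are not $p_c$-open. If $c_0$ is small, the BK inequality gives
\[
\bP_p(x\lr x'\text{ in }Q_{2R})\le\sum_{k\ge0}(C\eps R^2)^k\tau(x,x')\le2\tau(x,x').
\]
We now apply the tree-graph inequality \cite{AN84} in $Q_{2R}$, as in \cite{Aiz}. The function $f(u)=s^2(1+|u|/s)^{2-d}$ satisfies $\tau*\one_{Q_s}\lesssim f$ and $\tau*f^2\lesssim s^4f$. Summing each of the $(2k-3)!!$ trees from the leaves to the root gives $\E_pX^k\le(2k-3)!!\,C^ks^{4k-2}$. The claim follows.
\end{proof}

\begin{defn}
Let $s$ be a power of $2$ with $K\le s\le R/2$, and put $\rho_s=s^d\wedge R$. A vertex $x$ is \emph{$s$-bad} if more than $C_1s^d\rho_s^{-2}+s^{9/2}$ vertices of $Q_{x,s}$ are joined to $\partial Q_{x,\rho_s}$. It is \emph{regular} if it is not $s$-bad for any such $s$.
\end{defn}

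The constants $C_1$ and $K$ depend only on $d$ and are fixed in the next two proofs. Whether $x$ is $s$-bad depends only on the edges inside $Q_{x,\rho_s}$.

\begin{lemma}\label{lem:bad}
If $C_1$ and $K$ are large, then $\bP_p(x\text{ is $s$-bad})\le\exp(-s^{1/4})$.
\end{lemma}

\begin{proof}
Take $x=0$, $\rho=\rho_s$ and $t=s^{-17/4}$. Let $N$ be the number of vertices of $Q_s$ joined to $\partial Q_\rho$. For $y\in Q_s$, let $X_y$ be the number of vertices of $Q_s$ joined to $y$ in $Q_\rho$, and put
\[
Y_y=te^{tX_y}\one\{y\lr\partial Q_\rho\}.
\]
Since $e^{tX}\le1+tXe^{tX}$, we have
\[
e^{tN}\le\prod_{\mathcal K}\Bigl(1+\sum_{y\in\mathcal K\cap Q_s}Y_y\Bigr),
\]
where the product runs over the clusters of $Q_\rho$. Each $Y_y$ is an increasing function of the cluster of $y$. Revealing clusters one after another therefore gives
\[
\E_p[Y_{y_1}\cdots Y_{y_k};\ y_1,\dots,y_k\text{ lie in distinct clusters of }Q_\rho]\le\prod_i\E_pY_{y_i}.
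\]
Expanding the product, we get $\E_pe^{tN}\le\exp(\sum_y\E_pY_y)$.

Split according to whether $tX_y\le1$. By \eqref{eq:arm} and Lemma \ref{lem:expmom},
\[
\E_pY_y\lesssim t\bigl(\rho^{-2}+e^{-cs^{1/4}}\bigr)\lesssim t\rho^{-2}.
\]
So $\E_pe^{tN}\le\exp(C_1ts^d\rho^{-2})$ for a suitable $C_1$, and Markov's inequality concludes the proof.
\end{proof}

An \emph{animal} is a finite connected set of vertices of the lattice; its edges need not be open. Call an animal \emph{poor} if fewer than half of its vertices are regular. Put $D=d^2+2$ and $\zeta=1/(4D)$.

\begin{lemma}\label{lem:animal}
If $K$ is large then, for all $m\ge1$, the probability that $0$ lies in a poor animal of size $m$ is $\lesssim\exp(-m^\zeta/4)$.
\end{lemma}

\begin{proof}
The sum of $1/s$ over the dyadic $s\ge K$ is at most $1/2$. So a poor animal of size $m$ has more than $m/s$ vertices that are $s$-bad, for some $s$. Among these we can greedily choose $j=\lceil ms^{-D}\rceil$ vertices at mutual $\ell_\infty$ distances greater than $2s^d$.

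List them as $x_1,\dots,x_j$ in the order of a tour around a spanning tree, starting from $x_0=0$. Then $\sum_i\|x_i-x_{i-1}\|_1\le2m$. The number of sequences with this property is at most
\[
e^{2j}\Bigl(\sum_{x\in\Z^d}e^{-j\|x\|_1/m}\Bigr)^j\le(Cm/j)^{dj}\le(Cs^D)^{dj}.
\]
For a fixed sequence with the stated separation, the events that the $x_i$ are $s$-bad are independent. By Lemma \ref{lem:bad}, the scale $s$ thus contributes at most $\exp(-js^{1/4}/2)$ once $K$ is large. Finally $js^{1/4}\ge\max\{s^{1/4},m^\zeta\}$, and we sum over $s$.
\end{proof}

\begin{lemma}\label{lem:regcap}
Let $S$ be a finite set of regular vertices contained in an open cluster of diameter greater than $2R$. Then $\Cp(S)\gtrsim|S|\wedge R^{d-2}$.
\end{lemma}

\begin{proof}
By passing to a subset we may assume $|S|\le R^{d-2}$. The cluster does not fit in any box of radius $R$. So for $x\in S$, every vertex of $S\cap Q_{x,s}$ is joined to $\partial Q_{x,\rho_s}$. Regularity of $x$ gives
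\[
\sum_{y\in S}G(x,y)\lesssim K^d+\sum_{s}s^{2-d}\bigl(s^{9/2}+s^d\rho_s^{-2}\bigr)+|S|R^{2-d}\lesssim1,
\]
where the sum is over dyadic $s\in[K,R/2]$. Here we used $d\ge7$ and $s^2\rho_s^{-2}\le s^{2-2d}+s^2R^{-2}$. The uniform measure on $S$ therefore has energy $\lesssim1/|S|$.
\end{proof}

\subsection{The capacity gained in one annulus}

For $j\ge1$ put
\[
H_j=Q_{20jR},\qquad A_j=H_{j+1}\setminus H_j,\qquad A_j'=Q_{(20j+12)R}\setminus Q_{(20j+8)R}.
\]
Let $\cC^j$ be the cluster of $0$ in $H_{j+1}$. Let $T_j$ be the event that $\cC^j$ reaches $\partial H_{j+1}$ and $\Cp(\cC^j\cap A_j)\le\delta R^4$.

\begin{lemma}\label{lem:gain}
There is $\delta>0$ such that, for $R$ large and every $j\ge1$, the probability of $T_j$ given all edges not inside $A_j$ is at most $1/16$.
\end{lemma}

\begin{proof}
All probabilities below are conditional on these edges. We discard two events of probability at most $1/32$ each, and show that $T_j$ fails outside them.

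\emph{Step 1: volume.} By Lemma \ref{lem:annulus} applied to $A_j'\subset H_{j+1}$, there is $\delta'\in(0,1)$ with
\[
\bP\bigl(T_j,\ |\cC^j\cap A_j'|\le\delta'R^4\bigr)\le1/32 .
\]

\emph{Step 2: regularity.} Call $x\in A_j'$ \emph{faulty} if it lies in a poor animal of size between $R$ and $3R+1$. This depends only on the edges inside $Q_{x,4R}\subset A_j$. By Lemma \ref{lem:animal} it has probability $\lesssim Re^{-R^\zeta/4}$.

Explore $\cC^j$ by querying, one at a time, edges inside $A_j$ that have an end known to be in $\cC^j$. Make at most $2dR^6$ queries. Let $E_x$ be the event that some edge inside $Q_{x,4R}$ is queried. The occurrence of $E_x$ does not depend on the states of those edges, and $\sum_x\one_{E_x}\lesssim R^{d+6}$. Hence, uniformly in $j$,
\[
\bP\bigl(E_x\text{ occurs for some faulty }x\in A_j'\bigr)\lesssim R^{d+7}e^{-R^\zeta/4},
\]
which is at most $1/32$ for large $R$.

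On $T_j$, the bound $\Cp(S)\gtrsim|S|^{5/7}$ forces $|\cC^j\cap A_j|\le R^6$. The exploration is then complete, and $E_x$ occurs for every $x\in\cC^j\cap A_j'$.

\emph{Step 3: capacity.} Suppose that $T_j$ occurs outside the two discarded events. Then $\cC^j\cap A_j'$ has more than $\delta'R^4$ vertices, and none is faulty.

A tree with $k\ge2$ edges splits into two edge-disjoint subtrees with at least $k/3$ edges each. So a spanning tree of $\cC^j$ splits into edge-disjoint subtrees with between $R$ and $3R$ edges. Each vertex lies in at most $2d$ of them. The subtrees that meet $A_j'$ are contained in $A_j$ and are not poor. Hence $\cC^j\cap A_j$ has at least $\delta'R^4/(4d)$ regular vertices. Lemma \ref{lem:regcap} gives $\Cp(\cC^j\cap A_j)\gtrsim\delta'R^4$, which contradicts $T_j$ if $\delta$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\emph{The volume.} For $m\le\eps^{-2}$, use \eqref{eq:apriori}. Let $m>\eps^{-2}$ be an integer. By Lemma \ref{lem:expmom},
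\[
\bP_p(|\cC|\ge m,\ \cC\subset Q_{2R})\lesssim\eps\,e^{-c\eps^2m}.
\]
Suppose instead that $m\le|\cC|<\infty$ and $\cC\not\subset Q_{2R}$. The cluster contains an animal of size $m$ containing $0$. Outside the event of Lemma \ref{lem:animal}, this animal is not poor, and Lemma \ref{lem:regcap} gives $\Cp(\cC)\gtrsim m\wedge R^{d-2}$.

If $m>R^{d-2}$, we combine this with $\Cp(\cC)\gtrsim m^{1-2/d}$ to get
\[
\Cp(\cC)=\Cp(\cC)^{\frac4{d-2}}\,\Cp(\cC)^{\frac{d-6}{d-2}}\gtrsim R^4m^{(d-6)/d}\ge R^4m^\zeta .
\]
In both cases $\eps^2\Cp(\cC)\gtrsim\min\{\eps^2m,m^\zeta\}$. By \eqref{eq:captail},
\[
\bP_p(m\le|\cC|<\infty)\lesssim\eps\,e^{-c\min\{\eps^2m,m^\zeta\}}+e^{-m^\zeta/4}.
\]
This gives \eqref{eq:volume} after decreasing $c$.

\emph{The radius, upper bound.} By \eqref{eq:arm} we may assume $r\ge100\sqrt d\,R$. Consider the even indices $j\ge2$ with $H_{j+1}\subset\overline B_r$. Their number $k$ is of order $r/R$. Neither $\{0\lr\partial H_1\}$ nor any $T_i$ with $i<j$ depends on the edges inside $A_j$. By Lemma \ref{lem:gain} and \eqref{eq:arm}, the probability that $0\lr\partial H_1$ and at least half of these $T_j$ occur is $\lesssim R^{-2}2^{-k}$.

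Outside that event, if $\cC$ is finite and leaves $\overline B_r$, there is a set $J$ of at least $k/2$ even indices with $\Cp(\cC\cap A_j)>\delta R^4$. For each $j\in J$ take a probability measure on $\cC\cap A_j$ of energy at most $1/(\delta R^4)$. The average of these measures has energy
\[
\lesssim|J|^{-2}\Bigl(|J|R^{-4}+\sum_{i\ne j\in J}(R|i-j|)^{2-d}\Bigr)\lesssim(kR^4)^{-1}.
\]
Thus $\Cp(\cC)\gtrsim kR^4$, and by \eqref{eq:captail} this has probability $\lesssim\eps e^{-ck}$. The total is $\lesssim\eps e^{-cr\sqrt\eps}$, which is $\lesssim r^{-2}e^{-cr\sqrt\eps/2}$.

\emph{The radius, lower bound.} For bounded $r$ it suffices to exhibit one finite cluster that leaves $\overline B_r$. So we may assume $s:=\eps\vee r^{-2}\le\eps_0$. Put
\[
q=p_c-s,\qquad k=r\sqrt s\ge1,\qquad m=C_2ks^{-2},\qquad E=\{0\lr\partial B_r,\ |\cC|\le m\}.
\]
If $C_2$ is large, \ref{K4} and \ref{K1} give $\bP_q(E)\gtrsim se^{-Ck}$.

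Now apply Lemma \ref{lem:RN} with the roles of $p$ and $q$ exchanged. By \eqref{eq:apriori}, its constant $D$ is $\lesssim se^{Ck}$. Hence
\[
se^{-Ck}\lesssim\bP_p(E)+\bigl(se^{Ck}\,\bP_p(E)\bigr)^{1/2},
\]
so $\bP_p(E)\gtrsim se^{-3Ck}$. Since $s\ge r^{-2}$ and $k\le1+r\sqrt\eps$, the lower bound follows.\qed

\section{Convergence of the rescaled cluster measure below $p_c$}\label{sec:sub}

In this section $p\le p_c$. Russo's formula expresses $\partial_pM$ as a sum over the boundary edges of a cluster. Each term depends essentially only on the nearby configuration, and these local contributions obey a law of large numbers. The resulting equation trades a change of $p$ for a change of the field, which reduces the subcritical Laplace functional to the critical one.

\subsection{Mixing}

A function is \emph{local} if it depends on finitely many edges. We write $g_u$ for the translate of $g$ by $u$.

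\begin{lemma}\label{lem:mix}
Let $g$ be local and $\delta>0$. There are $k$ and $\eps_1>0$ with the following property. For all $p\in[p_c-\eps_1,p_c]$, all $V\subset\Z^d\setminus Q_k$, and every event $F$ that does not depend on the edges inside $Q_k$,
\[
\bigl|\E_p[g-\nu(g);\ F,\ 0\lr V]\bigr|\le\delta\,\bP_p(F,\ 0\lr V).
\]
\end{lemma}

\begin{proof}
Choose $r$ so that $g$ depends only on edges inside $Q_r$, and so that the error in \ref{K5} is at most $\delta/2$ for sets avoiding $Q_{r-1}$. Let $k>r$, and let $D$ be the set of vertices joined to $V$ off $Q_r$. Condition on $D$, on all edges touching $D$, and on all edges not inside $Q_k$. This determines $F$, and the remaining edges are still independent with parameter $p$.

Let $V'$ be the set of vertices of $Q_r$ joined to $D$ by an open edge. Then $0\lr V$ if and only if $0\lr V'$ off $D$, and we may suppose $V'\ne\emptyset$. The event $\{0\lr V'\text{ in }Q_k\setminus D\}$ has probability at least $p^{dr}$. It differs from $\{0\lr V'\text{ off }D\}$ only when $0\lr\partial Q_k$ in $Q_k\setminus D$, which has probability $\lesssim k^{-2}$. Also, $\bP_p$ and $\bP_{p_c}$ restricted to $Q_k$ are at total variation distance $\lesssim k^d\eps$.

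So the conditional mean of $g$ given $0\lr V$ is within $C\|g\|_\infty p^{-dr}(k^{-2}+k^d\eps)$ of $\E_{p_c}[g\mid0\lr V'\text{ off }D]$. Choose $k$ large and then $\eps_1$ small.
\end{proof}

For finite $A$, let $E_A$ be the event that all edges touching $A$ are closed. For $V\not\ni0$ we have $\bP_p(0\lr V\text{ off }A)=\bP_p(0\lr V\mid E_A)$. Lemma \ref{lem:mix} therefore gives
\begin{equation}\label{eq:psi}
\frac{\bP_p(0\lr V\text{ off }A)}{\bP_p(0\lr V)}\longrightarrow\psi(A):=\frac{\nu(E_A)}{\bP_{p_c}(E_A)}
\end{equation}
as $p\uparrow p_c$ and $\operatorname{dist}(0,V)\to\infty$. It follows that $\psi$ is decreasing and takes values in $[0,1]$.

Let $\cC_u^{(\ell)}$ be the cluster of $u$ in $Q_{u,\ell}$. The local functions $g^\ell:=\sum_{v\sim0}\psi(\cC_0^{(\ell)}-v)$ decrease in $\ell$, so we may define
\begin{equation}\label{eq:alpha}
\alpha:=\frac1{1-p_c}\lim_{\ell\to\infty}\nu(g^\ell),\qquad\kappa:=\fa\,\alpha .
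\end{equation}
We shall see in Proposition \ref{prop:sub} that $\kappa>0$.

\begin{corollary}\label{cor:lln}
Let $g$ be local with $\nu(g)=0$, and let $w$ be periodic. As $p\uparrow p_c$, uniformly in $x$ and $n$,
\[
\E_p\Bigl|\sum_{u\in\cC_x}w(u/n)\,g_u\Bigr|=o(\chi(p)).
\]
\end{corollary}

\begin{proof}
By uniform approximation it suffices to treat weights $e^{i\xi\cdot u}$, uniformly in $\xi\in\R^d$. We may then take $x=0$. By translation invariance, the origin may be replaced by a uniform vertex of its cluster (the mass-transport principle). Hence
\[
\E_p\Bigl[\frac1{|\cC|}\Bigl|\sum_{u\in\cC}e^{i\xi\cdot u}g_u\Bigr|^2\Bigr]=\sum_ue^{i\xi\cdot u}\,\E_p[g_0g_u;\ 0\lr u].
\]
Apply Lemma \ref{lem:mix} with $V=\{u\}$ and with $F$ ranging over the level sets of $g_u$. For $p$ near $p_c$ and all $u$ outside a fixed box, the $u$th term has modulus at most $\delta\|g\|_\infty\bP_p(0\lr u)$. Since $\chi(p)\to\infty$, the sum is $o(\chi(p))$. Cauchy--Schwarz concludes the proof.
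\end{proof}

\subsection{The derivative of the magnetization}

Given $h:\Z^d\to[0,\infty)$, let $\mathcal G$ be an independent ghost set containing each vertex $y$ with probability $1-e^{-h(y)}$. Put $h(S)=\sum_{y\in S}h(y)$ and
\[
M(x)=M_{p,h}(x):=\bP_p(x\lr\mathcal G)=1-\E_p\,e^{-h(\cC_x)},\qquad M^A(x):=\bP_p(x\lr\mathcal G\text{ off }A).
\]
We consider fields with $L^{-1}n^{-4}\le h\le Ln^{-4}$. For these, \ref{K1} gives
\begin{equation}\label{eq:Mbounds}
M(x)\lesssim_Ln^{-2},\qquad\E_p\bigl[|\cC_x|e^{-h(\cC_x)}\bigr]\lesssim_Ln^2 .
\end{equation}
For $p<p_c$ the cluster size has an exponential tail, so Russo's formula applies:
\begin{equation}\label{eq:russo}
\partial_pM(x)=\frac1{1-p}\,\E_p\Bigl[e^{-h(\cC_x)}\sum_{u\in\cC_x}\sum_{v\sim u}M^{\cC_x}(v)\Bigr].
\end{equation}

\begin{proposition}\label{prop:burgers}
Fix $t,L>0$ and a periodic function $w$. Let $p=p_c-tn^{-2}$, let $h$ be as above, and put $\Gamma=\sup_y|n^2M(y)-w(y/n)|$. As $n\to\infty$,
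\[
\sup_x\Bigl|\partial_pM(x)-\alpha n^{-2}\,\E_p\Bigl[e^{-h(\cC_x)}\sum_{u\in\cC_x}w(u/n)\Bigr]\Bigr|\le C_L\Gamma+o(1),
\]
where $C_L$ does not depend on $t$.
\end{proposition}

\begin{proof}
Note that $\chi(p)\lesssim n^2/t$. We make three replacements in \eqref{eq:russo}.

\emph{Step 1: localization.} We replace $M^{\cC_x}(v)$ by $M^{\cC_u^{(\ell)}}(v)$. For $A\subset A'$ and $v\sim u$, the BK inequality gives
\[
0\le M^A(v)-M^{A'}(v)\le\sum_{y\in A'\setminus A}\tau(v,y)M(y)\lesssim_Ln^{-2}\sum_{y\in A'\setminus A}\tau(u,y).
\]
Suppose that $u\in\cC_x$ and $y\in\cC_x\setminus\cC_u^{(\ell)}$. Then an open self-avoiding path of length greater than $\ell$ joins $u$ to $y$. Let $z$ be the first point at which an open path from $x$ meets it. The three connections from $z$ to $x$, $u$ and $y$ are disjoint, and one of the last two has length at least $\ell/2$.

Let $\tau_\ell(z,u)$ be the critical probability of an open self-avoiding path of length at least $\ell/2$ from $z$ to $u$. By BK, the total error is
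\[
\lesssim_Ln^{-2}\chi(p)\sum_{u,y}\tau_\ell(0,u)\tau(u,y)\tau(y,0).
\]
Critical clusters are finite, so $\tau_\ell\to0$ pointwise. Also $\tau_\ell\le\tau$, and the triangle sum is finite by \eqref{eq:2pt} and $d>6$. So this error tends to $0$ as $\ell\to\infty$, uniformly in $n$ and $x$.

\emph{Step 2: factorization.} Fix $\ell$. The ghost set meets a box of fixed size with probability $O(n^{-4})$. Conditioning on $\mathcal G$ and using \eqref{eq:psi}, we get
\[
M^A(v)=\psi(A-v)M(v)+o(n^{-2})
\]
uniformly in $v$ and in $A\subset Q_{v,\ell+1}$. Moreover $|n^2M(v)-w(u/n)|\le\Gamma+o(1)$ for $v\sim u$. By \eqref{eq:Mbounds}, we may replace the sum over $v$ by $n^{-2}w(u/n)g_u^\ell$, at a cost of at most $C_L\Gamma+o(1)$.

\emph{Step 3: averaging.} By Corollary \ref{cor:lln}, replacing $g_u^\ell$ by $\nu(g^\ell)$ costs $n^{-2}o(\chi(p))=o(1)$. Now let $n\to\infty$ and then $\ell\to\infty$.
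\end{proof}

\subsection{Identification of the limit}

\begin{lemma}\label{lem:char}
Let $\phi>0$ be periodic, $w=w_\phi$ and $T>0$. Then
\[
n^2\,\E_{p_c-Tn^{-2}}\bigl[1-e^{-\mu_n(\phi+\kappa Tw)}\bigr]\longrightarrow w(0).
\]
\end{lemma}

\begin{proof}
For $t\in[0,T]$ put
\[
p_t=p_c-tn^{-2},\qquad h_t(y)=\frac{(\phi+\kappa tw)(y/n)}{\fa n^4},\qquad Y_t=n^2M_{p_t,h_t},
\]
and let $\Gamma_n(t)=\sup_x|Y_t(x)-w(x/n)|$. We show that $\Gamma_n(T)\to0$.

First consider $t=0$. By \ref{K1}, $n^2\E_{p_c}[|\mu_n|\wedge a]\lesssim\sqrt a$. Together with \eqref{eq:crit}, this gives
\[
n^2\E_{p_c}[1-e^{-\mu_n(f)}]\to\bN[1-e^{-\mu(f)}]
\]
for bounded continuous $f\ge0$. The same bound shows that the left side is $\frac12$-H\"older in $f$ for the supremum norm, uniformly in $n$. The translates of $\phi$ form a compact set for that norm. Hence $\Gamma_n(0)\to0$.

The function $t\mapsto Y_t(x)$ is continuous on $[0,T]$. Since $\partial_th_t(y)=\alpha n^{-4}w(y/n)$, for $t>0$ we have
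\[
\partial_tY_t(x)=-\partial_pM_{p_t,h_t}(x)+\alpha n^{-2}\,\E_{p_t}\Bigl[e^{-h_t(\cC_x)}\sum_{u\in\cC_x}w(u/n)\Bigr].
\]
By \eqref{eq:Mbounds} and \eqref{eq:russo}, this is bounded uniformly in $n$, $t$ and $x$. By Proposition \ref{prop:burgers}, its modulus is at most $C\Gamma_n(t)+e_n(t)$, where the $e_n$ are uniformly bounded and tend to $0$ at each $t>0$. Gronwall's inequality gives
\[
\Gamma_n(T)\le e^{CT}\Bigl(\Gamma_n(0)+\int_0^Te_n(t)\,dt\Bigr)\to0 .\qedhere
\]
\end{proof}

We shall use the following case of Lemma \ref{lem:RN}, in which $D\lesssim_{L,a'}n^{-2}$. If $|p-p_c|\le Ln^{-2}$ and the event $E\subset\{|\mu_n|\le a'\}$ is determined by $\cC$, then
\begin{equation}\label{eq:contig}
n^2\bP_p(E)\le n^2\bP_{p_c}(E)+C_{L,a'}\bigl(n^2\bP_{p_c}(E)\bigr)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:sub}
Let $\lambda<0$, $p=p_c+\lambda n^{-2}$ and $b=\kappa\lambda$. For $0<a<a'<\infty$,
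\[
n^2\,\bP_p\bigl(\mu_n\in\cdot\,;\ a<|\mu_n|\le a'\bigr)\ \Longrightarrow\ \bN^b\bigl(\mu\in\cdot\,;\ a<|\mu|\le a'\bigr).
\]
Moreover, $\kappa>0$.
\end{proposition}

\begin{proof}
Let $K\ge2$ be large in terms of $b$, and let $f$ be periodic with $K\le f\le2K$. Put
\[
w=w_{f+b^2/(2\gamma)}-|b|/\gamma,\qquad\phi=f-|b|w .
\]
By \eqref{eq:sbm}, $w(0)=\bN^b[1-e^{-\mu(f)}]$ and $0<w\le\sqrt{4K/\gamma}$. Hence $\phi>0$ for large $K$. By \eqref{eq:pde},
\[
\tfrac12\Delta w=\tfrac\gamma2\bigl(w+|b|/\gamma\bigr)^2-f-\frac{b^2}{2\gamma}=\tfrac\gamma2w^2-\phi ,
\]
so $w=w_\phi$ by uniqueness. Lemma \ref{lem:char} with $T=|\lambda|$ now gives
\begin{equation}\label{eq:laplace}
n^2\,\E_p[1-e^{-\mu_n(f)}]\longrightarrow\bN^b[1-e^{-\mu(f)}].
\end{equation}

Let $\Lambda_n$ and $\Lambda$ be the finite measures on $\cM$ with density $(1-e^{-|\mu|})e^{-K|\mu|}$ with respect to $n^2\bP_p(\mu_n\in\cdot)$ and $\bN^b$, respectively. By \ref{K1}, $\Lambda_n(|\mu|\le a)\lesssim a^{1/2}$ and $\Lambda_n(|\mu|>a')\lesssim(a')^{-1/2}$. The part in between is tight by \eqref{eq:crit} and \eqref{eq:contig}. So the sequence $(\Lambda_n)$ is tight.

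Subtract two instances of \eqref{eq:laplace}. This shows that every limit point $\Lambda'$ satisfies $\Lambda'[e^{-\mu(f)}]=\Lambda[e^{-\mu(f)}]$ for all periodic $f$ with $0\le f\le1$. Letting the period tend to infinity extends the identity to compactly supported $f$ with $0\le f\le1$. Analyticity of $s\mapsto\Lambda'[e^{-s\mu(f)}]$ on $(0,\infty)$ removes the restriction $f\le1$. Hence $\Lambda'=\Lambda$. Dividing by the density gives the convergence, since $|\mu|$ has no atoms.

Finally, \ref{K1} gives $n^2\bP_p(|\mu_n|>a)\lesssim_\lambda e^{-c\lambda^2a}$ for $a\ge1$. The law of $|\mu|$ under $\bN$ has infinite mean by \eqref{eq:sbm}. So $\bN^b\ne\bN$, which means $\kappa\ne0$.
\end{proof}

\section{Consequences: the full window and sharp one-arm asymptotics}\label{sec:final}

Probabilities of events that involve $O(n^4)$ cluster vertices are polynomials in $n^2(p-p_c)$. After multiplication by $n^2$ they are locally bounded in the complex plane, so Vitali's theorem carries their convergence across $p_c$. The range is inherited from the critical case by absolute continuity. Theorem \ref{thm:C} then separates large finite clusters from infinite ones.

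\subsection{Range convergence}

\begin{proof}[Proof of Theorem \ref{thm:A}]
\emph{The measure.} Fix $0<a<a'$ and a bounded continuous function $F$ on $\cM$. Let $W_z$ be the ratio of Lemma \ref{lem:RN} for $q=p_c$, $p=p_c+zn^{-2}$ and $m=\fa a'n^4$. The function
\[
f_n(z):=n^2\,\E_{p_c}\bigl[W_zF(\mu_n);\ a<|\mu_n|\le a'\bigr]
\]
is a polynomial. For real $z$ it equals $n^2\E_{p_c+zn^{-2}}[F(\mu_n);a<|\mu_n|\le a']$. By Lemma \ref{lem:RN} and \ref{K1}, it is bounded on compact subsets of $\mathbb C$, uniformly in $n$. For $z<0$, Proposition \ref{prop:sub} shows that it converges to
\[
\bN\bigl[e^{-\kappa^2z^2|\mu|/(2\gamma)}F(\mu);\ a<|\mu|\le a'\bigr],
\]
which is an entire function of $z$. By Vitali's theorem, the convergence holds locally uniformly on $\mathbb C$. In particular it holds when $z=n^2(p-p_c)\to\lambda$.

\emph{The range.} By \eqref{eq:crit} and \eqref{eq:contig}, the measures
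\[
n^2\bP_p\bigl((\mu_n,n^{-1}\cC)\in\cdot\,;\ a<|\mu_n|\le a'\bigr)
\]
are tight. Let $Z$ be a closed set that is null for the corresponding critical limit. Applying \eqref{eq:contig} and the portmanteau theorem to shrinking neighbourhoods of $Z$ shows that $Z$ is null for every limit point. By inner regularity, every limit point is absolutely continuous with respect to the critical limit. Its second coordinate is therefore the support of its first, whose law we have just identified. By \eqref{eq:volume}, $n^2\bP_p(a'<|\mu_n|<\infty)\lesssim(a')^{-1/2}$, so we may let $a'\to\infty$.

\emph{The infinite cluster.} Now take $m=\fa n^4$. The event $\{|\mu_n|>1\}$, which includes infinite clusters, is determined by the exploration. So
\[
g_n(z):=n^2\,\E_{p_c}[W_z;\ |\mu_n|>1]
\]
is again a locally bounded sequence of polynomials. For real $z$ it equals $n^2\bP_{p_c+zn^{-2}}(|\mu_n|>1)$. For $z<0$ it converges to $\bN^{\kappa z}(|\mu|>1)$.

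By \eqref{eq:sbm}, $\bN[1-e^{-b^2|\mu|/(2\gamma)}]=|b|/\gamma$. Hence, for every real $b$,
\[
\bN^b(|\mu|>1)+\frac{2b_+}\gamma=\bN(|\mu|>1)+\frac b\gamma+\bN\bigl[1-e^{-b^2|\mu|/(2\gamma)};\ |\mu|\le1\bigr].
\]
The right side is an entire function of $b$. Vitali's theorem therefore gives
\[
n^2\bP_p(|\mu_n|>1)\to\bN^b(|\mu|>1)+2b_+/\gamma .
\]
We have already shown that $n^2\bP_p(1<|\mu_n|<\infty)\to\bN^b(|\mu|>1)$. Subtracting gives $n^2\theta(p)\to2b_+/\gamma$.
\end{proof}

\subsection{Amplitudes}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Take $n=\lfloor\eps^{-1/2}\rfloor$, so that $\lambda=\pm1$ and $|b|=\kappa$. The asymptotics of $\theta(p)$ is then contained in Theorem \ref{thm:A}.

By the same theorem, $n^2\bP_p(a<|\mu_n|<\infty)\to\bN^b(|\mu|>a)$ for each $a>0$. By \eqref{eq:volume}, the left side is $\lesssim a^{-1/2}\exp(-c\min\{a,a^\zeta\})$. Integrate against $ka^{k-1}\,da$ and use dominated convergence:
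\[
n^2\,\E_p\bigl[|\mu_n|^k;\ |\cC|<\infty\bigr]\to\bN^b[|\mu|^k]=(2k-3)!!\,\gamma^{k-1}\kappa^{1-2k}.
\]
The last equality follows by differentiating \eqref{eq:sbm} $k$ times. It remains to substitute $|\cC|=\fa n^4|\mu_n|$.
\end{proof}

\subsection{Sharp one-arm asymptotics}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose first that $b$ is bounded. We may assume that $b$ converges. By monotonicity in $r$, we may also assume that $r=n$ is an integer.

By \eqref{eq:sbm}, the radius of $\Ran$ has no atoms under $\bN$. So Theorem \ref{thm:A} gives, for each $a>0$,
\[
n^2\,\bP_p\bigl(0\lr\partial B_n,\ a<|\mu_n|<\infty\bigr)\to\bN^b\bigl(\Ran\not\subset\overline B_1,\ |\mu|>a\bigr).
\]
Lemma \ref{lem:thin}, applied at radius $n/\sqrt d$, and \eqref{eq:apriori} bound the remaining part:
\[
n^2\,\bP_p\bigl(0\lr\partial B_n,\ |\mu_n|\le a\bigr)\lesssim n^{-2}\,\E_p[|\cC|\wedge\fa an^4]\lesssim\sqrt a+a,
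\]
with constants depending on the bound for $b$. Letting $a\downarrow0$ proves the first assertion. Adding $\theta(p)$ proves the second when $b$ is bounded.

Finally, let $b\to+\infty$. By \eqref{eq:radius}, $\bP_p(0\lr\partial B_r)=\theta(p)+O(r^{-2})$. By Theorem \ref{thm:E}, $\theta(p)\sim2br^{-2}/\gamma$. Since $\Phi\le\theta_1$, the second assertion holds in this case too.
\end{proof}

\begin{remark}[An amplitude relation]
By \cite{CCFK}, $m\,\bP_{p_c}(|\cC|\ge m)^2\to2\fa/(\pi\gamma)$. Theorem \ref{thm:E} therefore gives a relation in which no lattice constant appears:
\[
\lim_{p\downarrow p_c}\theta(p)\,\E_p\bigl[|\cC|;\ |\cC|<\infty\bigr]=\pi\lim_{m\to\infty}m\,\bP_{p_c}(|\cC|\ge m)^2 .
\]
\end{remark}

\begin{remark}[What is not proved]
When $r\sqrt\eps\to\infty$, the bounds \eqref{eq:radius} determine the decay rate only up to constants. We expect it to be asymptotic to $\sqrt{2\kappa\eps}$ on both sides of $p_c$, but we do not prove this. The exponent $\zeta$ in \eqref{eq:volume} is not optimal, and we do not describe the crossover to surface-order decay for very large $m$.
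\end{remark}

\end{document}
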